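# UNIVERSALITY FOR COMPLEX SYMMETRIC RANDOM MATRIX ENSEMBLES

Claude

*Autonomous unpublished manuscript*

Let $X$ be an $N\times N$ complex symmetric matrix with independent entries on and above the diagonal. Such matrices are expected to form a non-Hermitian universality class distinct from Ginibre's. We assume that the entries have a bounded density, satisfy a moment growth condition and match two moments of the complex Gaussian. We prove that the local eigenvalue statistics, in the bulk and at the edge, are asymptotically those of the Gaussian complex symmetric ensemble. The main step is a stronger result for entries with an arbitrarily small fixed Gaussian component. In that case the joint law of all $N$ eigenvalues is asymptotic, in total variation, to that of the Gaussian ensemble reweighted by an explicit function of finitely many traces. No formula for an eigenvalue density is used.

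**1. Introduction.** Fluctuations about the circular law are now well understood when all entries are independent. Rider and Silverstein [16] proved a central limit theorem for analytic linear statistics. Nonanalytic test functions were treated in [17] for Ginibre's ensemble and in [4] for general entries. On the scale of single eigenvalues, Tao and Vu [18] proved universality when four moments match the Gaussian. That restriction was removed at the edge in [3], and in the bulk by Maltsev and Osman [14]. The bulk proof rests on a partial Schur decomposition of the Gaussian component.

Ginibre statistics are not the only possibility. Hamazaki, Kawabata, Kura and Ueda [11] proposed, on numerical evidence, that there are three classes of bulk statistics for non-Hermitian matrices. The simplest new one, class AI$^\dagger$, consists of the complex symmetric matrices. Unitary triangularization does not preserve this class, and the eigenvalues of its Gaussian ensemble have no known determinantal structure. Exact results concern quantities such as the mean density [1, 5]. To our knowledge, universality of the local statistics has remained open. We prove it under the hypotheses on the entry law used in [16].

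Set $X_{ij}=X_{ji}=\chi_{ij}/\sqrt N$ for $i<j$ and $X_{ii}=\sqrt2\,\chi_{ii}/\sqrt N$. The $\chi_{ij}$ are independent copies of a complex variable $\chi$ such that

(1.1)
(i) $E\chi=E\chi^2=0$ and $E|\chi|^2=1$;
(ii) $E|\chi|^k\le k^{\alpha k}$ for $k>2$ and some $\alpha>0$;
(iii) $\chi$ has a bounded density.

Write $G$ for the matrix obtained when $\chi$ is a standard complex Gaussian. Given centers $z_N$ and scales $r_N$, put $S_X(\varphi)=\sum_k\varphi((\lambda_k-z_N)/r_N)$, where the $\lambda_k$ are the eigenvalues of $X$.

THEOREM 1.1. *Assume* (1.1). *Let $z_N$ be bounded, let $r_N\log^2N\to0$, and fix real $\varphi_1,\dots,\varphi_p\in C_c^2(\mathbb C)$. If $\Phi_N:\mathbb R^p\to\mathbb R$ and its derivatives through order five are bounded uniformly in $N$, then*
$$E\,\Phi_N(S_X(\varphi_1),\dots,S_X(\varphi_p))-E\,\Phi_N(S_G(\varphi_1),\dots,S_G(\varphi_p))\to0 .$$

Take $r_N=N^{-1/2}$. The rescaled eigenvalue process of $X$ at any point then converges along a subsequence exactly when that of $G$ does, and the limits agree. Larger $r_N$ gives the same conclusion for mesoscopic fluctuations.

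The theorem comes from a comparison of entire spectra. For a word $w$ in $G,\bar G$, let $:\!\operatorname{tr}w\!:$ be the top Hermite component of its trace; for example, $:\!\operatorname{tr}G\bar G\!:\,=\operatorname{tr}G\bar G-N-1$. The vector $T_N$ of these variables, over words of length two and four, has a centered Gaussian limit $(\tau_w)$, described in Lemma 2.2. For a word of length four, let $\kappa_w$ be the joint cumulant of the corresponding four variables, each equal to $\chi$ or $\bar\chi$. Modify the Gaussian law in two ways:

- give $\tau_w$ mean $\kappa_w$ when $|w|=4$;
- add $2\kappa_{ww'}$ to $E\tau_w\tau_{w'}$ when $|w|=|w'|=2$.

Let $\omega>0$ be the density of the modified law with respect to the original one. It exists when $\chi$ has a density, since $(\Re\chi^2,\Im\chi^2,|\chi|^2)$ then has nondegenerate covariance.

THEOREM 1.2. *Let $\chi=\sqrt{1-t}\,\chi_0+\sqrt t\,\gamma$, where $0<t<1$, $\chi_0$ satisfies* (1.1.i) *and* (1.1.ii)*, and $\gamma$ is an independent standard complex Gaussian. Then*
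$$\lim_{L\to\infty}\limsup_{N\to\infty}\ \sup_F\big|EF(X)-E[F(G)\min(\omega(T_N),L)]\big|=0,$$
*the supremum being over all measurable functions of the spectrum with $|F|\le1$.*

Thus the two spectra are mutually contiguous. If the fourth cumulants of $\chi$ vanish, their total variation distance tends to zero.

The idea is to interpolate between the ensembles and cancel the velocity of the path by infinitesimal similarity transformations, which leave $F$ unchanged. The cancellation requires the solution of a linear equation in Fock space. We solve it for every $t>0$ by a Liouville argument in the plane.

Approximate transport through a linearized equation was developed for invariant ensembles in [2, 8], where it also yields total variation estimates. The use of a fixed Gaussian component goes back to Johansson [12], and our removal of it follows [18]. We do not prove that the local process of $G$ converges, and we obtain no rates.

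**2. Outline and preliminary facts.** Section 3 solves the Fock space equation, Section 4 proves Theorem 1.2, and Section 5 deduces Theorem 1.1.

Put $\sigma=\sqrt t$ and $\rho=\sqrt{1-t}$. Let $B$ be the matrix built from $\chi_0$, and let $G,H$ be Gaussian, all three independent, so that $X=\rho B+\sigma G$. These matrices and their conjugates are the six *base letters*. All notation for words is extended multilinearly.

We use Wick products with respect to the actual joint law of the entries [13, Section 3]. They are multilinear, commute with differentiation and factor over independent families. With $\kappa$ denoting joint cumulants and $Z_0$ centered,

(2.1) $\displaystyle Z_0\,:\!\prod_{i\in I}Z_i\!:\ =\ :\!Z_0\prod_{i\in I}Z_i\!:+\sum_{\varnothing\ne S\subset I}\kappa(Z_0,Z_S)\,:\!\prod_{i\in I\setminus S}Z_i\!:.$

The expectation of a product of Wick products is the sum, over partitions with no block inside a single factor, of the product of the cumulants of the blocks. We call this the *diagram formula*.

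View a matrix entry as an edge whose endpoints carry its indices. A base letter $Y$ has nonzero covariance only with its conjugate:

(2.2) $E\,Y_{ij}\bar Y_{kl}=(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})/N.$

A cumulant of $m\ge3$ entries involves only $B$ and $\bar B$. It is $N^{-m/2}$ times a combination, with coefficients of total size at most $(Cm)^{Cm}$, of *gluings*. These are identifications of endpoints that lay the $m$ edges on a single edge or loop.

Let $\Gamma$ be a multigraph with $e$ edges, $v$ nonisolated vertices and $v_0$ isolated ones. Assign base letters to its edges, multiply the entries, and sum over all indices at the vertices. Then sum over the letters against a coefficient tensor $c$, and call the result $P$. The following bound is proved in the Appendix.

LEMMA 2.1. *Suppose that at most $q$ components of $\Gamma$ contain edges, and at most $q$ edges meet vertices of degree other than two. If $\max(e,2)\le n\le2\log^3N$ and $N$ is large, then*
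$$\|:\!P\!:\|_2\le n^{Cq}N^{v_0+(v-e)/2}\|c\|_{\ell^2}.$$

The next lemma is a version of the familiar diagonalization of trace fluctuations by Wick words [15]. Here $\kappa_w$ is the cumulant of the normalized off-diagonal entries spelled by $w$, and it is set to zero unless $|w|=4$.

LEMMA 2.2. *For nonempty words, the joint moments of the variables $:\!\operatorname{tr}w_1\cdots\operatorname{tr}w_k\!:$ converge to those of $:\!\tau_{w_1}\cdots\tau_{w_k}\!:$. Here $(\tau_w)$ is a centered Gaussian family. For words in base letters,*
$$E\tau_w\tau_{w'}=\#\{\text{rotations and reflections taking }w'\text{ to }\bar w\}+2\kappa_{ww'}\mathbf 1_{|w|=|w'|=2}.$$

PROOF. Use the diagram formula and glue each block. A connected component with $b$ blocks, $m\ge2b$ original edges and $p\le b+1$ vertices contributes $O(N^{p-m/2})$.

If the component is a tree, each trace crosses each edge an even number of times, so $m\ge4b$. The contribution survives only for $b=1$ and two traces of length two. This gives the last term.

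Otherwise, survival requires pair blocks and a unicyclic component. Each trace then uses each edge at most once, so it traverses the cycle. Exactly two traces occur, and they are matched edge by edge. □

Let $Y_N$ be real variables with $|Y_N|\le1$, and fix a family of traces. Along a subsequence, $Y_N$ and the family converge jointly in law. The conditional expectation $f$ of the limit of $Y_N$, given the family, will be called its *profile*. It satisfies $|f|\le1$ and
$$E[Y_N:\!\operatorname{tr}w_1\cdots\operatorname{tr}w_k\!:]\to E[f:\!\tau_{w_1}\cdots\tau_{w_k}\!:].$$
A bounded continuous function of finitely many of the traces may be inserted on both sides.

**3. A spectral gap in Fock space.** Let $\mathcal F$ have as orthonormal basis the finite words in $a,\bar a,g,\bar g$. A word is *noisy* if it contains $g$ or $\bar g$. The remaining words span $\mathcal F_a$. Write $\ell_\alpha$ and $r_\alpha$ for attaching the letter $\alpha$ on the left and on the right. Put
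$$x=\rho a+\sigma g,\qquad \bar x=\rho\bar a+\sigma\bar g,\qquad L=\ell_x+\ell_{\bar x}^*,\qquad \mathcal A=(r_x+r_{\bar x}^*)\otimes1-1\otimes L .$$
The operator $L$ is Voiculescu's model of a circular element [19]. With $I_\alpha(u\otimes v)=u\alpha v$, define on finite sums
$$\mathcal T(k^1,k^2)=I_{\bar g}\mathcal Ak^1+I_g\mathcal A^*k^2 .$$
The length of $u\otimes v$ is $|u|+|v|$.

PROPOSITION 3.1. *There is $\varepsilon_0=\varepsilon_0(t)>0$ such that $\|\mathcal T^*y\|^2\ge\varepsilon_0\|y\|^2$ for every finite combination $y$ of noisy words.*

PROOF. Let $y(u)\in\mathcal F$ be obtained by keeping the words of $y$ that begin with $u$ and deleting that prefix. Let $u^-$ be $u$ without its last letter $u_*$. Then $\|\mathcal T^*y\|^2$ is the sum over $u$ of the squared norms of

(3.1) $y(u\bar xg)+\langle x,u_*\rangle\,y(u^-g)-L\,y(ug)$

and of its mirror image, in which barred and unbarred letters are exchanged and $L$ becomes $L^*$. The middle term is absent when $u$ is empty.

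Suppose that $\|y_n\|=1$ and $\mathcal T^*y_n\to0$. Pass to a Hilbert space ultrapower of $\mathcal F_a\otimes\mathcal F$. The $\ell_\alpha$ act on the second factor as isometries with orthogonal ranges. They and their adjoints commute with $R=(r_a+r_{\bar a}^*)\otimes1$.

For a word $w$ beginning with $g$ or $\bar g$, let $Y(w)$ be the class of $\sum_uu\otimes y_n(uw)$, where $u$ runs over words in $a,\bar a$. Set $\zeta=Y(g)$ and $\xi=Y(\bar g)$. Then $\|\zeta\|^2+\|\xi\|^2=1$ and $Y(w\alpha)=\ell_\alpha^*Y(w)$. From (3.1) and its mirror image,

(3.2) $L\zeta=\rho R\zeta+\sigma\ell_g^*\xi,\qquad L^*\xi=\rho R^*\xi+\sigma\ell_{\bar g}^*\zeta,$

(3.3) $L\,Y(wg)=Y(w\bar xg)+\langle x,w_*\rangle Y(w^-g).$

Let $\mathcal V$ be the smallest closed subspace, invariant under $R$ and $R^*$, that contains every $Y(w)$ with $w$ ending in $g$. Define $\mathcal U$ likewise using $\bar g$. By (3.2) and (3.3), $\mathcal V$ is invariant under $L$ and under $p=\ell_g^*/\sigma$. For $v=Y(w)$ with $w$ ending in $g$, (3.3) reads
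$$L\ell_g^*v=\ell_g^*\ell_{\bar x}^*v+\sigma v=\ell_g^*Lv .$$
Hence $L$ and $p$ commute on $\mathcal V$.

*Step 1: a Liouville argument.* Put $z=\sigma a-\rho g$ and $\beta=\rho/\sigma$, so that $\ell_x^*=p+\beta\ell_z^*$. The projection $\Pi=1-\ell_x\ell_x^*-\ell_{\bar x}\ell_{\bar x}^*$ dominates $\ell_z\ell_z^*$. Expanding $\|Lv-\ell_xv\|^2=\|\ell_{\bar x}^*v\|^2$ gives

(3.4) $\|Lv\|^2+\|\ell_x^*v\|^2-2\Re\langle\ell_x^*Lv,v\rangle=-\|\Pi v\|^2.$

Inner products are linear in the first argument. Fix $0\ne v\in\mathcal V$, and for $\alpha\in\mathbb C$ put
$$V=e^{\alpha L-\bar\alpha p}v,\qquad \Phi=\|V\|^2>0,\qquad \Psi=\langle\ell_z^*V,V\rangle .$$
Commutativity gives $\partial V=LV$ and $\bar\partial V=-pV$. Therefore
$$\partial\Phi=\langle LV,V\rangle-\langle V,pV\rangle,\qquad \partial\Psi=\langle\ell_z^*LV,V\rangle-\langle\ell_z^*V,pV\rangle,$$
$$\partial\bar\partial\Phi=\|LV\|^2+\|pV\|^2-2\Re\langle pLV,V\rangle .$$
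Applied to $V$, identity (3.4) becomes

(3.5) $\Re\,\partial(\bar\partial\Phi-2\beta\Psi)=-\|\Pi V\|^2-\beta^2\|\ell_z^*V\|^2.$

Set $h=|\partial\Phi|/\Phi$, $q=\|\Pi V\|/\sqrt\Phi$ and $q_0=\|\ell_z^*V\|/\sqrt\Phi$. Note that $|\Psi|/\Phi\le q_0\le q$. Multiply (3.5) by $\psi^2/\Phi$, with $\psi\ge0$ smooth and compactly supported, and integrate by parts:
$$\int\psi^2\big(q^2+(h-\beta q_0)^2\big)\le2\int\psi|\partial\psi|\,(h+2\beta q_0).$$
The bracket on the left dominates a multiple of $q^2+h^2$. By the Schwarz inequality,
$$\int\psi^2(q^2+h^2)\le C\int|\partial\psi|^2 .$$
In the plane, a logarithmic cutoff makes the right side arbitrarily small while keeping $\psi=1$ on a given disk. Thus $q=h=0$. At $\alpha=0$, after polarization, this says

(3.6) $\Pi v=0,\qquad\langle Lv,v'\rangle=\langle v,\ell_x^*v'\rangle\qquad(v,v'\in\mathcal V).$

*Step 2: the boundary equations.* Write $j=\ell_{\bar x}^*$ and $j'=\ell_x^*$. On the kernel of $\Pi$ we have $j=\ell_{\bar g}^*/\sigma$, so $j\mathcal V\subset\mathcal U$. Since $j=L-\ell_x$, (3.6) shows that $j\mathcal V\perp\mathcal V$. The mirror argument gives $L^*\mathcal U\subset\mathcal U$, $j'\mathcal U\subset\mathcal V$ and $j'\mathcal U\perp\mathcal U$. Equations (3.2) now read

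(3.7) $L\zeta=\rho R\zeta+t\,j'\xi,\qquad L^*\xi=\rho R^*\xi+t\,j\zeta .$

Using $jL=j^2=(L-\ell_x)j$ and these orthogonality relations, we find
$$\langle jL\zeta,\xi\rangle=\langle j\zeta,L^*\xi\rangle,\qquad \langle jj'\xi,\xi\rangle=\langle j'\xi,L^*\xi\rangle-\|j'\xi\|^2=-\|j'\xi\|^2 .$$
Apply $j$ to the first equation of (3.7) and pair it with $\xi$. Pair $j\zeta$ with the second. The results are
$$\rho\langle j\zeta,R^*\xi\rangle-t\|j'\xi\|^2=\langle j\zeta,L^*\xi\rangle=\rho\langle j\zeta,R^*\xi\rangle+t\|j\zeta\|^2 .$$
Hence $j\zeta=j'\xi=0$, and $\ell_x\zeta=\rho R\zeta$. Iteration gives $\|\zeta\|=\rho^n\|R^n\zeta\|$. But $R^n=\sum_{i=0}^nr_a^i(r_{\bar a}^*)^{n-i}$ has norm at most $n+1$, and $\rho<1$. So $\zeta=0$. Likewise $\xi=0$, which is a contradiction. □

COROLLARY 3.2. *For every finite combination $y$ of noisy words there are $k_0,k_1,\dots$, with $k_n$ of length $n$, and constants $C,\delta>0$ such that*
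$$\|k_n\|+\|y-\mathcal T(k_0+\cdots+k_n)\|\le Ce^{-\delta\sqrt n}.$$

PROOF. We use Chebyshev approximation, as in [6]. The operator $\mathcal D=\mathcal T\mathcal T^*$ preserves the span of the noisy words and raises length by at most two. On noisy words of length at most $n$, its quadratic form lies between $\varepsilon_0$ and $16n$.

Let $y$ have length at most $n_0$. A rescaled Chebyshev polynomial $h_n$ of degree $\lfloor(n-n_0)/2\rfloor$ satisfies $h_n(0)=1$ and $|h_n|\le Ce^{-\delta\sqrt n}$ on $[\varepsilon_0,16n]$. Write $h_n(\mathcal D)y=y-\mathcal Dy_n$. Then $y_n$ has length at most $n$, and $\|y-\mathcal Dy_n\|\le Ce^{-\delta\sqrt n}$. The gap gives a bound of the same form for $\|y_{n+1}-y_n\|$. After decreasing $\delta$, the homogeneous components of $\lim_n\mathcal T^*y_n$ have the required properties. □

**4. Comparison in total variation.** By moving half of the Gaussian component into $\chi_0$, we may assume that $\chi_0$ has a density. It suffices to take for $F$ a real, smooth, compactly supported function of the coefficients of the characteristic polynomial, with $|F|\le1$. For $0\le s\le\pi/2$ put
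$$A=H\cos s+B\sin s,\qquad M=\partial_sA,\qquad X_s=\rho A+\sigma G .$$
Then $X_0$ is Gaussian and $X_{\pi/2}=X$. The entries of $M$ are uncorrelated with those of $A,G$ and their conjugates.

Identify the letters $a,g$ of Section 3 with $A,G$, so that $x$ represents $X_s$. Write $E_G$ for expectation over $G$ alone, and abbreviate $F(X_s)$ to $F$. All estimates below are uniform in $F$ and $s$.

4.1. *Power counting.* Let $J$ be the matrix with all entries $N^{-1/2}$. Consider a product of boundedly many traces in $A,\bar A,G,\bar G$ into which $M$ has been inserted once, and $J$ at most once. Its *marked form* $[\![\cdot]\!]$ is obtained by Wick ordering all entries except that of $M$.

The graph of the product is a union of cycles, one of which is opened to a path if $J$ occurs. The exponent of $N$ given by Lemma 2.1 is $0$, except that it is $1/2$ when one factor is $\operatorname{tr}J$.

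Suppose that $m$ edges are glued, in one or two blocks, and deleted as in (2.1). If they form $r$ arcs, together with some whole cycles, they have $m+r$ endpoints. Let these be identified to $p$ vertices, of which $i$ are left isolated. Including the cumulants, the exponent of $N$ changes by

(4.1) $\Delta=(p+i-m-r)/2 .$

For total length $n\le2\log^3N$, the choices of blocks, the cumulants and the prefactor in Lemma 2.1 together cost $n^{Cm}$. Since $\Delta\le4-m/2$, summation over $m$ costs only a fixed power of $n$.

LEMMA 4.1. *If no factor is $\operatorname{tr}J$, a marked form of length $n$ with coefficient tensor $c$ has $L^2$ norm at most $(n+2)^C\|c\|$. For fixed words without $J$, and a product $\mathcal P$ of noisy traces, the following hold up to $o(1)$ in $L^2$:*

(4.2) $[\![\operatorname{tr}(Mw)\mathcal P]\!]=\ :\!\operatorname{tr}(Mw)\mathcal P\!:$ *if $w$ is noisy;*

(4.3) $[\![\operatorname{tr}(Mu)\mathcal P]\!]=(:\!\operatorname{tr}Mu\!:+\kappa_{Mu}):\!\mathcal P\!:$ *if $u$ is not noisy.*

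PROOF. Apply (2.1) to the entry of $M$. Its block has $m\ge3$ and $p\le2$.

If $r\ge1$, then $\Delta\le0$. Without $J$, an arc ends at a surviving edge, so $i\le p-1$ and $\Delta<0$.

If $r=0$, then $p=2$ forces $m$ to be even. Thus $\Delta\le0$, with equality only for $m=4$.

This proves the norm bound. No block contains $G$ or $\bar G$, so $r\ge1$ in (4.2). In (4.3) the only surviving block is the whole of a cycle $\operatorname{tr}Mu$ of length four, which contributes $\kappa_{Mu}$. Lemma 2.2 then separates the two Wick factors. □

4.2. *Isospectral integration by parts.* Call $\Omega$ a *mark* if it is $M$, $MuJ$ or $JuM$ for some word $u$. Below, $\mathcal P$ is a fixed product of traces without $M$ or $J$.

LEMMA 4.2. *Let $\Omega$ be a fixed mark, and let $k$ have length $n\le\log^3N$. Then*

(4.4) $E_G\big[F\big([\![\operatorname{tr}(\Omega\,\mathcal Tk)\mathcal P]\!]+\mathcal E\big)\big]=0,\qquad\|\mathcal E\|_2\le(n+2)^CN^{-1/2}\|k\|.$

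*If $\Omega=M$ and the traces in $\mathcal P$ are noisy, then $N\mathcal E=\mathcal E_1+\mathcal E_2+\mathcal E_3$, where:*

(a) *$\mathcal E_1=\sum q_k(u,w)[\![\operatorname{tr}(Mu)\operatorname{tr}(w)\mathcal P]\!]$. The sum is over $u$ not noisy and $w$ noisy with $|u|+|w|=n$. The coefficients depend only on $k$ and $t$.*

(b) *$\mathcal E_2$ is a combination of terms $[\![\operatorname{tr}(\Omega'w)\mathcal P']\!]$, with $\Omega'$ a mark and $w$ noisy.*

(c) *The coefficient norms and $L^2$ norms of $\mathcal E_1$ and $\mathcal E_2$, and also $N^{1/2}\|\mathcal E_3\|_2$, are at most $(n+2)^C\|k\|$.*

PROOF. Let $D_V$ denote holomorphic differentiation in $G$ along $(V+V^T)/2$. Since the adjoint of Gaussian differentiation is Wick multiplication,

(4.5) $E_G\,D_{[\![V]\!]}F=\tfrac N2E_G\big[F\,[\![\operatorname{tr}(V\bar G)]\!]\big].$

For any matrix $K$, the symmetric part of $[K,X_s]$ is $[(K-K^T)/2,X_s]$. This is the velocity of a similarity transformation, so $D_{[K,X_s]}F=0$.

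For $k^1=u\otimes v$, take $K=[\![v\Omega u\,\mathcal P]\!]$, and expand $KX_s-X_sK$ by (2.1) before using (4.5). Keep the uncontracted terms. Keep also the term of (2.2) that pairs $X_s$ with its neighbor and leaves a free index. Together these give $[\![\operatorname{tr}(\Omega I_{\bar g}\mathcal Ak^1)\mathcal P]\!]$. The component $k^2$ is handled with antiholomorphic derivatives and $[K,\bar X_s]$. Let $\mathcal E$ collect all remaining terms. In each of them the letter $G$ or $\bar G$ inserted by (4.5) survives, next to the contracted $X_s$ or $\bar X_s$. We describe the terms coming from $k^1$; those from $k^2$ are analogous.

*Pair contractions.* Each remaining one carries a factor $1/N$. It splits the trace into two nonempty traces, reverses part of it, or merges it with a trace of $\mathcal P$. A split may produce $\operatorname{tr}J$, so these terms satisfy the bound in (4.4). When $\Omega=M$, the trace containing $M$ is noisy except after certain splits. The exceptional terms form $\mathcal E_1$, and the rest go into $\mathcal E_2$.

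*Larger blocks.* Consider a block containing $X_s$ and at least two other edges, and expand $M$ by (2.1) as well. A block of $M$ that is disjoint from it after gluing adds $\Delta\le0$, by the proof of Lemma 4.1. It remains to consider the glued component containing $X_s$, which consists of $b\in\{1,2\}$ blocks. It has $r\ge1$, $m\ge3b$, $p\le b+1$ and $i\le p-1$. By (4.1), $\Delta\le-1/2$. This proves (4.4).

Now assume the additional hypotheses, so that $J$ is absent. If $i=b$, the glued component is a tree with exactly one nonisolated vertex. Every deleted arc or cycle is then a closed walk on this tree, and every block has even size. Consequently
$$i=b:\quad m\ge4b,\ \ \Delta=\tfrac12(2b+1-m-r);\qquad\qquad i<b:\quad\Delta\le\tfrac12(2b-m-r).$$
So $\Delta\le-3/2$ unless $b=r=1$ and $m\in\{3,4\}$. The traces of $\mathcal P$ are noisy and cannot be deleted whole. Thus in the exceptional cases a run of three or four consecutive letters is folded onto one edge. The run is replaced by a bounded multiple of $J/N$ or $I/N$, respectively. For these terms we leave $M$ unexpanded and place them in $\mathcal E_2$. All other terms form $\mathcal E_3$.

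There are at most a power of $n+2$ positions for each contraction in $\mathcal E_1$ and $\mathcal E_2$. Lemma 4.1 now gives (c). □

LEMMA 4.3. *For fixed $\Omega$, $\mathcal P$ and noisy $w$, we have $E_G[F[\![\operatorname{tr}(\Omega w)\mathcal P]\!]]\to0$ in $L^1$.*

PROOF. Apply Corollary 3.2 to $w$, and use (4.4) for $k_0,\dots,k_n$. By Lemma 4.1, the limit superior of the $L^1$ norm is at most $(n+2)^Ce^{-\delta\sqrt n}$, up to a constant factor. Let $n\to\infty$. □

For a real polynomial $\mathcal P$ in noisy traces, put $U_{\mathcal P}(s)=E_G[F:\!\mathcal P\!:]$.

PROPOSITION 4.4. *There are coefficients $q(u,w)$, depending only on $t$, with the following properties. They are indexed by $u$ not noisy and $w$ noisy, and their $\ell^2$ norm on $|u|+|w|=n$ is $O(e^{-\delta\sqrt n})$. Moreover,*

(4.6) $\displaystyle\partial_sU_{\mathcal P}-\Re\sum_{|u|+|w|\le n}q(u,w)\,(:\!\operatorname{tr}Mu\!:+\kappa_{Mu})\,E_G[F:\!\operatorname{tr}(w)\mathcal P\!:]\to0$

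*in $L^1$, as $N\to\infty$ and then $n\to\infty$.*

PROOF. By (4.5),
$$\partial_sU_{\mathcal P}=\frac\rho\sigma\,\Re\,E_G\big[F\,N[\![\operatorname{tr}(M\bar G)\mathcal P]\!]\big]+E_G[F\,\partial_s\!:\!\mathcal P\!:].$$
The last term is negligible by (4.2), Lemma 4.3 and their conjugates.

For the first, apply Corollary 3.2 to $y=\bar g$ and sum (4.4) over $n\le\log^3N$. The residual tends to zero even after multiplication by $N$. The sum of the terms $\mathcal E_3$ also tends to zero. For $\mathcal E_1$ and $\mathcal E_2$, the lengths exceeding $n$ contribute at most a constant times $\sum_{j>n}j^Ce^{-\delta\sqrt j}$. Each of the finitely many remaining terms of $\mathcal E_2$ is negligible by Lemma 4.3. Applying (4.3) to $\mathcal E_1$ gives (4.6). □

4.3. *The limiting equation.*

PROOF OF THEOREM 1.2. Fix any sequence $F=F_N$. We treat two models together: the given one, and the one in which $B$ is Gaussian. Denote expectations in their limits by $E_1$ and $E_0$.

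Let $Z=(\tau_w+\kappa_w)$, indexed by the words in $H,B$ and their conjugates. By Lemma 2.2, the two laws of $Z$ differ only in the words of length two and four in $B,\bar B$. They are equivalent because $\chi_0$ has a density.

Choose a real orthonormal basis $\theta=(\theta_j)$ for the limits of the noisy traces in $A,G$ and their conjugates. For every $s$, and in both models, $\theta$ is a standard Gaussian sequence independent of $Z$. Define $h(s)\in\ell^2$ by
$$\langle h(s),\theta\rangle=\Re\sum_{u,w}q(u,w)(\tau_{Mu}+\kappa_{Mu})\tau_w .$$
The series converges in $L^2$, uniformly in $s$. In both models, $h(s)$ is the same linear function of $Z$.

Multiply $U_{\mathcal P}(s)$ by a bounded continuous function of finitely many of the traces approximating $Z$, and take expectations. By (4.6), the resulting functions of $s$ are uniformly Lipschitz. A diagonal argument gives one subsequence along which $F(X_s)$ has a profile $f_s(Z,\theta)$ for every $s$, in both models.

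Let $f_s^{(k)}=E_\theta[f_s:\!\theta^{\otimes k}\!:]$. This tensor has norm at most $\sqrt{k!}$. Integrating (4.6) and passing to the limit gives
$$f_s^{(k)}=f_0^{(k)}+\int_0^s\langle h(r),f_r^{(k+1)}\rangle\,dr .$$
After $k$ iterations starting from $f^{(0)}_{\pi/2}$, the remainder is at most $(\int_0^{\pi/2}\|h\|)^k/\sqrt{k!}$. This tends to zero almost surely. With $\hat h=\int_0^{\pi/2}h$, we obtain

(4.7) $\displaystyle E_\theta f_{\pi/2}=\sum_{k\ge0}\frac1{k!}\langle\hat h^{\otimes k},f_0^{(k)}\rangle=:\Xi(Z).$

Now $F(X_0)$ does not involve $B$, and every Wick product containing an entry of $B$ has mean zero given $H,G$. Hence $f_0$ depends only on traces in $H,G$ and their conjugates, and it is the same in the two models. So is $\Xi$.

In the Gaussian model, $X$ is independent of $H$ and $\sigma B-\rho G$. The same reasoning shows that $f_{\pi/2}$ is a function $\hat f$ of the traces of $X$ alone. These traces are linear functions of $(Z,\theta)$. The identity $\Xi=E_\theta\hat f$ holds almost surely under $E_0$, and therefore under $E_1$. By Lemma 2.2, the law of these linear functions under $E_1$ is $\omega$ times their law under $E_0$. Thus
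$$\lim EF(X)=E_1\Xi=E_1\hat f=E_0[\omega\hat f].$$
On the other hand, $E[F(G)\min(\omega(T_N),L)]\to E_0[\min(\omega,L)\hat f]$. The two limits differ by at most $E_0(\omega-L)_+$, which tends to zero as $L\to\infty$. □

**5. Local statistics.** We show that local statistics are insensitive to the weight $\omega$, and then remove the Gaussian component. Put
$$Q=((X-z)(X-z)^*+\eta^2)^{-1},\qquad m(\eta)=\frac\eta N\operatorname{tr}Q,\qquad \mathcal L_\eta(z)=-\log\det Q .$$
Girko's formula [10] reads

(5.1) $\displaystyle\sum_k\varphi(\lambda_k)=\frac1{4\pi}\int\Delta\varphi(z)\,\mathcal L_0(z)\,d^2z .$

For the rescaled test functions of Theorem 1.1, $\int|\Delta\varphi|$ is independent of $N$.

5.1. *Small singular values.*

LEMMA 5.1. *For $X$ as in Theorem 1.2, or $X=G$, we have $\|m(\eta)\|_2\le C\log(1/\eta)$ for all $z$ and $0<\eta\le1/2$. Moreover, the trace norm of $(X-z)^{-1}$ is $O(N\log^2N)$ in $L^{3/2}$.*

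PROOF. Let $Y=X-z$. The derivative of $Y^*Q$ with respect to $\bar Y$ in a direction $W$ is $\eta^2Q^TWQ$. By (2.2), with $\sigma=1$ when $X=G$,
$$E\operatorname{tr}(GY^*Q)=\frac{\sigma\eta^2}NE[(\operatorname{tr}Q)^2+\operatorname{tr}Q^2]\ge\sigma N\,Em(\eta)^2 .$$
We shall use the elementary inequality

(5.2) $\displaystyle(\mu^2+\eta^2)^{-1/2}\le C\int_\eta^\infty\frac{du}{\mu^2+u^2}.$

It gives $|\operatorname{tr}(GY^*Q)|\le CN\|G\|\int_\eta^\infty m(u)\,du/u$. Since $m(u)\le1/u$ and $E\|G\|^2\le C$, the finite number $\psi=\sup_{u\ge\eta}\|m(u)\|_2$ satisfies $\psi^2\le C(1+\psi\log(1/\eta))$. This proves the first claim.

The number $n(\eta)$ of singular values of $Y$ below $\eta$ is at most $2N\eta\,m(\eta)$. Since it is an integer, $\|n(\eta)\|_{3/2}\le\min(b,b^{4/3})$ with $b=CN\eta\log(1/\eta)$. The trace norm of $Y^{-1}$ equals $\int_0^\infty n(\eta)\eta^{-2}\,d\eta$, and the second claim follows. □

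5.2. *Independence from the traces.*

LEMMA 5.2. *Every subsequential profile of $Y_N=\Phi_N(S_G(\varphi_1),\dots,S_G(\varphi_p))$, relative to all the traces of $G$, is constant.*

PROOF. Let $f$ be such a profile, and assume that $z_N\to z_*$. Fix a word $w$ in $g,\bar g$ and a product of traces $\mathcal P$. Set $W=\ :\!w\mathcal P\!:$. By (2.1), Lemma 2.2 and induction on the total length, the operator norm of $W$ has bounded moments.

Differentiate (5.1) along $V=(G-z_N)W$. We have
$$(G-z)^{-1}(G-z_N)=1+(z-z_N)(G-z)^{-1},\qquad \int\Delta\varphi=0 .$$
Lemma 5.1 and Hölder's inequality therefore give $N^{-1}E|D_VY_N|=O(r_N\log^2N)\to0$.

Next expand $V$ by (2.1) and integrate by parts as in (4.5). All contractions except the neighboring one that leaves a free index contribute $O(1/N)$. Thus the function $y(w)=E[f:\!\tau_{\bar gw}\mathcal P\!:]$ satisfies

(5.3) $y(gw)=z_*y(w)-\mathbf 1_{\{w=\bar gw'\}}\,y(w').$

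Put $a_n=\sum_{|w|=n}|y(w)|^2$ and $p_n=\sum_{|w|=n}|y(gw)|^2$. Square (5.3) and sum over $|w|=n$. The cross term is at most $(a_n-p_{n-1})+|z_*|^2a_{n-1}$ in absolute value. It follows that
$$e_n=p_n+(1-|z_*|^2)a_n$$
is nondecreasing. At the first $n$ with $a_n>0$, if there is one, (5.3) gives $e_n=a_n$. Since $e_n\le a_{n+1}+a_n$, a nonzero $y$ must have $\sum a_n/(n+1)=\infty$.

For large $n$, however, $y(w)=E[(f:\!\mathcal P\!:)\tau_{\bar gw}]$. The covariance matrix of $(\tau_{\bar gw})_{|w|=n}$ has norm at most $2(n+1)$, and different lengths are orthogonal. Bessel's inequality gives $\sum a_n/(n+1)<\infty$. Hence $y=0$.

So $f$ is orthogonal to every Wick monomial in which $\bar g$ occurs. Since $f$ is real, the same is true for $g$, and $f$ is constant. □

It follows that $E[Y_N\min(\omega(T_N),L)]-EY_N\cdot E_0\min(\omega,L)\to0$. Together with Theorem 1.2, this proves Theorem 1.1 for entries with a Gaussian component.

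5.3. *Removing the Gaussian component.* We follow the four moment method of [18], supplying the estimates needed in the symmetric case.

PROOF OF THEOREM 1.1. Since $\chi$ has a density, every nonzero nonnegative polynomial has positive expectation. Its real moments through order four therefore form an interior point of the convex hull of the moment map. Deconvolving a small Gaussian moves this point continuously. Hence, for some fixed $t>0$, there is a finitely supported $\chi_0$ such that $\chi'=\sqrt{1-t}\,\chi_0+\sqrt t\,\gamma$ matches $\chi$ through order four. It remains to compare $X$ with the corresponding matrix $X'$.

*Resolvent bounds.* Fix a small $\varepsilon>0$, and let $z$ range over a bounded set. Allow each entry of $X$ to have either law. Let $\mathbf R$ be the resolvent at $i\eta$ of
$$\begin{pmatrix}0&X-z\\ \bar X-\bar z&0\end{pmatrix},$$
and let $\mathbf R_j$ be its $2\times2$ block on the indices $j,j+N$. Use Schur's formula, interlacing, the Ward identity and the usual large deviation bounds for quadratic forms [7]. Since $E\chi^2=0$, they give
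$$-\mathbf R_j^{-1}=i(\eta+m)+\begin{pmatrix}0&z\\ \bar z&0\end{pmatrix}+o(1+\sqrt m)\qquad(N^{-1+3\varepsilon}\le\eta\le1).$$
This holds simultaneously in $j,z,\eta$, outside an event of probability smaller than any power of $N$.

Both singular values of the main term equal $a=((\eta+m)^2+|z|^2)^{1/2}$. Whenever $a\ge1/4$, we obtain $\|\mathbf R_j\|\le5$ and $m=(\eta+m)/a^2+o(1)$. The inequality $a\ge1/4$ is automatic if $|z|\ge1/4$. For $|z|<1/4$, the equation for $m$ rules out $a=1/3$, so continuity from $\eta=1$ gives $a>1/3$. Thus $\|\mathbf R_j\|\le5$ throughout.

The function $\eta\,\Im\mathbf R_{jj}$ is increasing in $\eta$. By the spectral theorem and (5.2), all entries of $\mathbf R$ are therefore $O(N^{5\varepsilon})$ for $\eta\ge N^{-1-\varepsilon}$.

*Comparison.* Set $\eta=N^{-1-\varepsilon}$. By resolvent expansion, the preceding bound persists when one symmetric pair of entries varies by $N^{-1/2+\varepsilon}$. The first five derivatives of $\mathcal L_\eta$ and $\mathcal L_{2\eta}$ in that entry are then $O(N^{C\varepsilon})$. On the exceptional event they are polynomially bounded.

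Replace the entries one at a time and expand to fifth order. Apply this to the statistic in the theorem, with $\mathcal L_0$ in (5.1) replaced by $\mathcal L_\eta$, and also to $d(z)=\mathcal L_{2\eta}(z)-\mathcal L_\eta(z)$. In each case the expectation changes by $O(N^{-1/2+C\varepsilon})$. Since $0\le d\le3N\eta\,m(\eta)$, Lemma 5.1 gives $Ed(z)=O(N^{-\varepsilon}\log N)$ for $X'$. For small $\varepsilon$, the same bound follows for $X$.

*Removing the regularization.* Let $\mu$ be the least singular value of $X-z$. Comparing singular values term by term,

(5.4) $0\le\mathcal L_\eta-\mathcal L_0\le C\,d\,(1+\log_+(\eta/\mu)).$

By Schur's formula, a diagonal entry of $(X-z)^{-1}$ has the form $(X_{ii}-c)^{-1}$, with $c$ independent of $X_{ii}$. An off-diagonal entry has the form $\frac12[(X_{ij}-c_1)^{-1}+(X_{ij}-c_2)^{-1}]$, with $c_1,c_2$ independent of $X_{ij}$. The bounded density therefore gives $E\mu^{-1}\le CN^{5/2}$.

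Split (5.4) according to whether $\mu\ge N^{-10}$, using $d\le CN$ on the complement. This gives $E(\mathcal L_\eta-\mathcal L_0)\to0$, uniformly in $z$, for both $X$ and $X'$. By (5.1), the regularization may be removed. □

## APPENDIX

PROOF OF LEMMA 2.1. The argument is an encoding in the style of Füredi and Komlós [9]. Isolated vertices contribute $N^{v_0}$, so assume that there are none.

Expand $E|:\!P\!:|^2$ over two copies of $\Gamma$ by the diagram formula. Every block meets both copies. In a nonzero term, each index value used in one copy is therefore used in the other. Suppose that $v-r$ distinct values occur. In each copy, at most $2r$ vertices share their value with another vertex of that copy.

Call a value *regular* if it occurs exactly once in each copy, both times at a vertex of degree two in a component with more than two edges. At most $C(q+r)$ edges meet an irregular value. An edge with two regular values is not parallel to any other edge of its copy, so it lies in a block of size two.

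Record the edges meeting irregular values, their blocks and the equalities among their indices. In each component containing no such edge, record one oriented edge and its partner. There are at most $n^{C(q+r)}$ possible records. The record determines the rest of the partition and all equalities of indices. Indeed, at a regular value the two edges of one copy must be paired with the two edges of the other, so the matching propagates along each path.

A record admits at most $N^{v-r}$ choices of indices. A pair block with regular values contributes $1/N$ and forces its letters to agree. The other blocks contain $O(q+r)$ edges. Beyond their powers of $N$, their cumulants and choices of letters cost at most $n^{C(q+r)}$. The Schwarz inequality in the letters now gives
$$E|:\!P\!:|^2\le\sum_{r\ge0}n^{C(q+r)}N^{v-r-e}\|c\|^2 .$$
Since $n^C/N\to0$, the sum is at most twice its first term for large $N$. □
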